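\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem*{restated}{Theorem 1}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\dv}{div}

\title{A short proof that double bubbles minimize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hass and Schlafly proved that the double bubble is the unique surface of least area enclosing two equal volumes in $\R^3$. We give a short proof. If a better surface existed, then after optimizing over volumes and surface tensions there would be one with less Willmore energy than a double bubble. The Li--Yau inequality at a triple point rules this out. The proof uses no computer, symmetry argument, second variation or regularity theorem, and it covers unequal volumes as well.
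\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to give a short proof that the best way to enclose and separate two equal volumes in $\R^3$ is a \emph{double bubble}. For equal volumes this surface consists of two congruent spherical caps and a flat disk. All three are bounded by the same circle, along which they make angles of $120^\circ$.

The first proof is due to Hass and Schlafly \cite{HS}. It starts from the existence and regularity theorems of Almgren \cite{A} and Taylor \cite{T}. A symmetry argument of White and the structure theory of Hutchings \cite{Hu} leave a two-parameter family of surfaces of revolution, which is eliminated by computer. Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR} replaced the computation by an instability argument valid for all volumes, and Reichardt \cite{R} extended it to all dimensions. Lawlor \cite{La} found a shorter proof, which allows the interfaces to carry different weights. He reduces to surfaces of revolution, establishes their regularity, and estimates the overlap of their Gauss images. Milman and Neeman \cite{MN} gave a proof based on regularity theory and the second variation. Most recently, Wang \cite{Wa} and Xu \cite{X} proved Sullivan's multi-bubble conjecture, which contains the theorem. They combine a concavity theorem for a transport problem on the sphere, a maximum principle along M\"obius orbits, and a limit from the sphere to Euclidean space.

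Our argument is special to $\R^3$. It is built on the Willmore energy $W=\int H^2$, where $H$ is the sum of the principal curvatures. The Li--Yau inequality \cite{LY} says that a surface with a point of density $\Theta$ has $W\ge16\pi\Theta$. Where three sheets meet the density is $3/2$, so $W\ge24\pi$. For a double bubble equality holds, and the same is true of the weighted version of the inequality.

Now divide the area of a competitor by that of the double bubble with the same volumes. Following Lawlor, minimize this ratio over all competitors, all volumes and all weights at once, and call the minimum $\mu$. Varying the weights shows that each interface of a minimizer has $\mu$ times the area of the corresponding piece of the double bubble. Varying the volumes shows that it has $\mu$ times the mean curvature. So its Willmore energy is $\mu^3$ times that of the double bubble, and the Li--Yau inequality at a triple point forces $\mu\ge1$. The case of equality gives uniqueness.

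We never need to know in advance that a minimizer is symmetric, smooth, connected or bounded. The only results we quote are the classical isoperimetric inequality and the basic properties of sets of finite perimeter listed in Section~\ref{sec:density}.

The closest earlier work is \cite{La}. The idea of minimizing the ratio, which Lawlor calls \emph{unification}, and the resulting comparison of areas and mean curvatures are his. That a double bubble is extremal for the Li--Yau inequality is also known; see \cite[\S5]{BZ} and \cite{RS}. The step we believe to be new is to put these two facts together. Other borrowed ideas are credited where they are used.

The main result is the following.

\begin{main}\label{thm:main}
Among all surfaces in $\R^3$ that enclose and separate two regions of the same given volume, the double bubble has least area, and no other surface does.
\end{main}

\begin{maincor}\label{cor:main}
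If a surface of area $a$ encloses and separates two regions of volume $v$ each, then $a^3\ge243\pi v^2$. Equality characterizes the double bubble.
\end{maincor}

As in \cite{HS}, a surface here is piecewise smooth and contains the boundaries of the two regions, which need not be connected. We will work in a larger class. A \emph{cluster} is a partition $E=(E_0,E_1,E_2)$ of $\R^3$ into measurable regions such that $E_1$ and $E_2$ have finite volume and finite perimeter. Sets of volume zero are ignored. We write $v(E)=(|E_1|,|E_2|)$, and $P$ for perimeter. The \emph{interface} $\Sigma_{ij}=\partial^*E_i\cap\partial^*E_j$ is the intersection of two reduced boundaries. It has area $A_{ij}(E)$ and a unit normal $\nu_{ij}$ pointing from $E_i$ to $E_j$.

The weights will be the side lengths of a \emph{triangle}, by which we mean a triple $z=(z_0,z_1,z_2)$ of noncollinear points of $\R^3$ with $z_0=0$. Put $z_{ij}=z_i-z_j$ and $w_{ij}=|z_{ij}|$. By the strict triangle inequality, $w_{ij}=c_i+c_j$ for positive numbers $c_0,c_1,c_2$. Their sum is the semiperimeter $s$. The \emph{weighted area} of $E$ is
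\[
F(E,z)=\sum_{i<j}w_{ij}A_{ij}(E)=\sum_i c_iP(E_i).
\]
It is the total mass of the \emph{area measure} $\sigma$ of $E$, which equals $w_{ij}\HH^2$ on $\Sigma_{ij}$. Ordinary area corresponds to an equilateral triangle of side one.

The weighted analogues of double bubbles are the \emph{standard bubbles} defined in Section~\ref{sec:standard}. We deduce Theorem~\ref{thm:main} from the next statement, which Lawlor \cite{La} proved for piecewise smooth competitors.

\begin{main}\label{thm:general}
Fix a triangle $z$ and volumes $v_1,v_2>0$. A cluster with these volumes minimizes $F(\cdot,z)$ if and only if it is congruent to the standard bubble with these volumes.
\end{main}

Section~\ref{sec:density} proves the Li--Yau inequality, and Section~\ref{sec:standard} describes the standard bubbles. In Section~\ref{sec:exist} we minimize the ratio and compute the Willmore energy of a minimizer. Section~\ref{sec:triple} finds points of high density on it, and Section~\ref{sec:min} completes the proof.

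\section{Area and density}\label{sec:density}

We use the following standard facts about sets of locally finite perimeter; see \cite{Ma}. Throughout, $\iota(t)=(36\pi t^2)^{1/3}$ is the area of a sphere enclosing volume $t$.

\begin{enumerate}
\item[(a)] The reduced boundary $\partial^*A$ is rectifiable, its area is $P(A)$, and the divergence theorem holds on it. Each measurable subset of it has density one at almost all of its points. If $\partial A$ has finite area, then $A$ has finite perimeter and $\partial^*A\subset\partial A$. In a cluster, $\partial^*E_i$ is the disjoint union of its two interfaces, up to a set of area zero.
\item[(b)] A sequence of sets with locally bounded perimeters has a subsequence converging in $L^1_{\rm loc}$. Perimeter in an open set is lower semicontinuous under this convergence.
\item[(c)] If $|A|<\infty$ then $P(A)\ge\iota(|A|)$. For every unit cube $Q$ we have $|A\cap Q|^{2/3}\le C(P(A;Q)+|A\cap Q|)$, with $C$ universal.
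\item[(d)] For almost every ball $B$ with a given center, the set that agrees with $A'$ inside $B$ and with $A$ outside has perimeter
\[
P(A';B)+P(A;\R^3\setminus\overline B)+\HH^2((A\triangle A')\cap\partial B).
\]
\item[(e)] Under the flow of a smooth compactly supported field $X$, the initial derivatives of $|A|$ and $P(A)$ are $\int_{\partial^*A}X\cdot\nu$ and $\int_{\partial^*A}\dv_\Sigma X$. Here $\nu$ is the outer normal and $\dv_\Sigma$ is the tangential divergence.
\end{enumerate}

Let $\sigma$ be a finite measure given by a weight times area on a rectifiable set with unit normal $\nu$. We say that $\sigma$ \emph{has mean curvature $H$} if $H$ is a bounded function and
\begin{equation}\label{eq:H}
\int\dv_\Sigma X\,d\sigma=\int H\,X\cdot\nu\,d\sigma
\end{equation}
for all smooth compactly supported fields $X$. In that case we put
\[
W=\int H^2\,d\sigma,\qquad f_y(x)=\frac{(x-y)\cdot\nu(x)}{|x-y|^2}.
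\]
The next lemma is the Li--Yau inequality with its remainder term. The proof is Simon's \cite{Si}; see also the appendix of \cite{KS}.

\begin{lemma}\label{lem:LY}
Suppose that $\sigma$ has mean curvature $H$. Then $\sigma(B_r(y))\le Cr^2$ with $C$ independent of $y$ and $r$. At every point $y$ the density $\Theta(y)=\lim_{r\to0}\sigma(B_r(y))/\pi r^2$ exists, and
\begin{equation}\label{eq:LY}
W=16\pi\Theta(y)+\int(4f_y-H)^2\,d\sigma .
\end{equation}
In particular $f_y\in L^2(\sigma)$.
\end{lemma}

\begin{proof}
Take $y=0$ and a radius with $\sigma(\partial B_r)=0$. Since $\sigma$ is finite, mollifying and cutting off shows that \eqref{eq:H} holds for $X=x/\max(|x|,r)^2$. The tangential divergence of this field is $2/r^2$ in $B_r$ and $2f_0^2$ outside. Completing the square gives
\[
\frac{16\,\sigma(B_r)}{r^2}+\int_{\R^3\setminus B_r}(4f_0-H)^2\,d\sigma
=\int_{\R^3\setminus B_r}H^2\,d\sigma+\frac8{r^2}\int_{B_r}H\,x\cdot\nu\,d\sigma .
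\]
The last term is at most $8\sup|H|\,\sigma(B_r)/r$ in absolute value. Hence $\sigma(B_r)\le Wr^2/8$ when $r\sup|H|\le1$. For larger $r$ a quadratic bound follows from the finiteness of $\sigma$. The last term therefore tends to zero with $r$, and \eqref{eq:LY} follows by monotone convergence.
\end{proof}

\section{Standard bubbles}\label{sec:standard}

In this section we characterize standard bubbles as the maximizers of a volume integral. This lets us differentiate their area without computing it. The description of the regions is the Voronoi description of \cite{MN}, and the maximum problem is a Euclidean counterpart of the transport problem used in \cite{Wa} and \cite{X}.

Let $\xi=4x/|x|^2$. Given a triangle $z$ and \emph{pressures} $p_1,p_2>0$, put $p_0=0$, $p_{ij}=p_i-p_j$ and
\[
g_i=z_i\cdot\xi-p_i .
\]
The \emph{standard bubble} $S=S(p,z)$ is the cluster whose region $S_i$ is the set where $g_i$ is the largest of $g_0,g_1,g_2$.

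In the variable $\xi$ the regions are three wedges with a common edge. Their faces are perpendicular to the sides of the triangle, and $\xi=0$ is interior to the wedge where $g_0$ is largest. The map $x\mapsto\xi$ is an inversion. So $S_1$ and $S_2$ are bounded, and the interfaces are three spherical caps bounded by one circle through the origin, the middle one possibly a flat disk. If $z$ is equilateral they meet at $120^\circ$, and $S$ is a double bubble.

For a vector $b\ne0$ consider the field
\[
Y_b=\frac{2(b\cdot x)x}{|x|^2}-b .
\]
H\'elein \cite{He} used such fields to calibrate circles, and we will assign one to each region, as in the paired calibrations of \cite{LM}. Since $Y_b$ is the reflection of $b$ in the line through $x$, we have $Y_b\cdot Y_{b'}=b\cdot b'$. Also $\dv Y_b=b\cdot\xi$. The field is bounded, so its singularity at the origin does not affect the divergence theorem.

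The level set $b\cdot\xi=t$ is the sphere or plane $t|x|^2=4b\cdot x$. On it $Y_b$ equals the gradient of $t|x|^2/4-b\cdot x$. So if $\nu$ is the unit normal pointing out of $\{b\cdot\xi>t\}$, then
\begin{equation}\label{eq:normal}
|b|\,\nu=Y_b=\tfrac12tx-b .
\end{equation}
It follows that the level set has mean curvature $H=t/|b|$ and that $4f_0=H$ on it.

\begin{lemma}\label{lem:one}
For every set $A$ of finite volume, $\int_Ab\cdot\xi\,dx\le|b|\,\iota(|A|)$.
\end{lemma}

\begin{proof}
Among sets of a given volume, the integral is largest on the set $\{b\cdot\xi>t\}$, $t>0$, having that volume. This set is a ball. By \eqref{eq:normal} and the divergence theorem, the integral over it is $|b|$ times its area.
\end{proof}

For disjoint sets $E_1,E_2$ of finite volume define
\[
M(E,z)=\int_{E_1}z_1\cdot\xi\,dx+\int_{E_2}z_2\cdot\xi\,dx .
\]

\begin{lemma}\label{lem:standard}
Let $S=S(p,z)$.
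\begin{enumerate}
\item The area measure of $S$ has mean curvature $p_{ij}/w_{ij}$ on $\Sigma_{ij}$, and its Willmore energy is $16\pi s$.
\item For every triangle $z'$,
\[
M(S,z')=\sum_{i<j}\frac{z'_{ij}\cdot z_{ij}}{w_{ij}}\,A_{ij}(S).
\]
In particular $M(S,z)=F(S,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma_{ij}$, equation \eqref{eq:normal} holds with $b=z_{ij}$ and $t=p_{ij}$. Adding these three equations along the common circle gives
\begin{equation}\label{eq:balance}
w_{01}\nu_{01}+w_{12}\nu_{12}+w_{20}\nu_{20}=0 .
\end{equation}
A quarter turn about the tangent to the circle takes these normals to the conormals of the caps. So \eqref{eq:balance} says exactly that the boundary terms cancel when $\dv_\Sigma X$ is integrated by parts, and \eqref{eq:H} holds. At the origin each cap has density $1/2$, so $\Theta(0)=s$. Since $4f_0=H$, Lemma~\ref{lem:LY} gives $W=16\pi s$.

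For the second assertion, apply the divergence theorem to $Y_{z'_i}$ on $S_i$ for $i=1,2$, and add. The resulting integrand on $\Sigma_{ij}$ is $Y_{z'_{ij}}\cdot\nu_{ij}=z'_{ij}\cdot z_{ij}/w_{ij}$.
\end{proof}

For $v=(v_1,v_2)$ with $v_i\ge0$, define
\[
I(v,z)=\sup\{M(E,z): E_1\cap E_2=\emptyset,\ |E_1|=v_1,\ |E_2|=v_2\}.
\]
Rotating $z$ does not change $I$, and $I$ scales in $v$ and $z$ as weighted area does. Any sets with volumes $v+v'$ can be split into sets with volumes $v$ and $v'$, so
\begin{equation}\label{eq:subadd}
I(v+v',z)\le I(v,z)+I(v',z).
\end{equation}

\begin{proposition}\label{prop:I}
Suppose that $v_1,v_2>0$.
\begin{enumerate}
\item There is exactly one $p$ for which $S=S(p,z)$ has volumes $v$. This bubble is the only maximizer in the definition of $I$, and $I(v,z)=F(S,z)$.
\item The function $I$ is continuous in $(v,z)$. It is $C^1$ in $v$, with gradient $p$.
\end{enumerate}
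\end{proposition}

\begin{proof}
Put $\Psi(p)=\int\max(g_0,g_1,g_2)\,dx$. For any $E$ with volumes $v$,
\begin{equation}\label{eq:dual}
M(E,z)=p\cdot v+\sum_i\int_{E_i}g_i\,dx\le p\cdot v+\Psi(p),
\end{equation}
with equality only if $E=S(p,z)$. By scaling, $\int\max(g_i,0)\,dx$ is a positive multiple of $p_i^{-2}$ for $i=1,2$. So the right side of \eqref{eq:dual} is finite, and tends to infinity as $p$ leaves compact subsets of the open quadrant. It therefore has a minimum. Dominated convergence gives $\partial\Psi/\partial p_i=-|S_i|$, so at a minimum $S(p,z)$ has volumes $v$.

Whenever $S(p,z)$ has volumes $v$, it gives equality in \eqref{eq:dual} and is the only maximizer. It is thus determined by $v$, and the radii $2w_{0i}/p_i$ of its outer caps determine $p$. With Lemma~\ref{lem:standard} this proves the first assertion.

We have also shown that $I(v,z)=\min_p\,(p\cdot v+\Psi(p))$. The minimizer $p(v)$ is unique and stays in a compact set when $v$ does, so it is continuous in $v$. The inequalities
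\[
p(v')\cdot(v'-v)\le I(v',z)-I(v,z)\le p(v)\cdot(v'-v)
\]
then show that $I$ is $C^1$ in $v$ with gradient $p$. Finally, Lemma~\ref{lem:one} gives $|I(v,z)-I(v,z')|\le\sum_{i=1,2}|z_i-z_i'|\,\iota(v_i)$.
\end{proof}

\section{Existence and first variation}\label{sec:exist}

Let $\mu$ be the largest constant such that
\begin{equation}\label{eq:mu}
F(E,z)\ge\mu\,I(v(E),z)
\end{equation}
for all clusters $E$ and all triangles $z$. Standard bubbles show that $\mu\le1$, and our goal is to prove that $\mu=1$. Call $(E,z)$ \emph{extremal} if both volumes are positive and equality holds in \eqref{eq:mu}.

We first check that the volumes and weights cannot degenerate on a cluster that beats the standard bubble by a definite factor. Write $\iota_1=\iota(v_1)$, $\iota_2=\iota(v_2)$ and $\iota_0=\iota(v_1+v_2)$. Each of these numbers is at most the sum of the other two.

\begin{lemma}\label{lem:nondeg}
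Suppose that $v=v(E)\ne0$ and $F(E,z)\le(1-\varepsilon)I(v,z)$ with $\varepsilon>0$. Then $\varepsilon\iota_k\le2\iota_i$ and $\varepsilon c_i\le2c_k$ for all $i\ne k$.
\end{lemma}

\begin{proof}
Let $L=\sum_ic_i\iota_i$. The isoperimetric inequality gives $L\le F(E,z)$, and so $\varepsilon L\le I-L$. On the other hand, for $\{i,j,k\}=\{0,1,2\}$,
\[
I\le w_{ik}\iota_i+w_{jk}\iota_j=L+c_k(\iota_i+\iota_j-\iota_k)\le L+2c_k\iota_i .
\]
For $k=0$ the first inequality is immediate from Lemma~\ref{lem:one}. For $k=2$ it follows from the same lemma on writing $M=\int_{E_1\cup E_2}z_2\cdot\xi+\int_{E_1}z_{12}\cdot\xi$, and the case $k=1$ is symmetric. Thus $\varepsilon L\le2c_k\iota_i$. Using $L\ge c_k\iota_k$ gives the first conclusion, and in particular every $\iota_i$ is positive. Using $L\ge c_i\iota_i$ gives the second.
\end{proof}

The next proof is the usual concentration-compactness argument \cite{Li}. It is short because the volumes are free, so we may discard whatever escapes to infinity.

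\begin{proposition}\label{prop:exist}
An extremal pair exists.
\end{proposition}

\begin{proof}
If $\mu=1$, take a standard bubble. Otherwise choose pairs $(E^n,z^n)$ with $F/I\to\mu<1$, scaled so that $v_1+v_2=1$ and $s=1$. By Lemma~\ref{lem:nondeg} the volumes and the $c_i$ are bounded away from zero. So the perimeters are bounded, and we may assume that $z^n$ converges to a triangle $z$.

Summing (c) over a grid of unit cubes gives
\[
|E_1^n|\le C\sup_Q|E_1^n\cap Q|^{1/3}\,\bigl(P(E_1^n)+|E_1^n|\bigr).
\]
So some unit cube contains a definite volume of $E_1^n$. After translating and passing to a subsequence, $E^n$ converges in $L^1_{\rm loc}$ to a cluster $E$ with $|E_1|>0$.

Choose $k_n\to\infty$ so slowly that $|(E^n_i\triangle E_i)\cap B_{k_n+1}|\to0$ for $i=1,2$. The volume of $E_1^n\cup E_2^n$ in the shell $k_n<|x|<k_n+1$ then tends to zero. So there are spheres in these shells, satisfying (d), that meet $E_1^n\cup E_2^n$ in area tending to zero. They cut $E^n$ into an inner cluster $G^n$ and an outer cluster $K^n$, with $G^n\to E$ in $L^1$. Omitting $z^n$ from the notation and using \eqref{eq:subadd}, we get
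\[
F(G^n)+F(K^n)\le F(E^n)+o(1)\le\mu I(v(G^n))+\mu I(v(K^n))+o(1).
\]
Applying \eqref{eq:mu} to $K^n$ leaves $F(G^n)\le\mu I(v(G^n))+o(1)$.

Since $|E_1|>0$, the isoperimetric inequality bounds $F(G^n)$ away from zero. Thus $F/I\to\mu$ along $G^n$ as well, and Lemma~\ref{lem:nondeg} shows that $|E_2|>0$. Lower semicontinuity of perimeter and continuity of $I$ now give $F(E,z)\le\mu I(v(E),z)$.
\end{proof}

It follows that $\mu>0$. From now on, $(E,z)$ is any extremal pair, $\sigma$ is its area measure, and $S=S(p,z)$ is the standard bubble with the same volumes $v$.

\begin{proposition}\label{prop:variation}
We have $A_{ij}(E)=\mu A_{ij}(S)$, and $\sigma$ has mean curvature $\mu p_{ij}/w_{ij}$ on $\Sigma_{ij}$. Consequently the Willmore energy of $\sigma$ is
\begin{equation}\label{eq:W}
W=16\pi\mu^3s .
\end{equation}
\end{proposition}

\begin{proof}
First vary the triangle. For every $z'$ we have
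\[
F(E,z')\ge\mu I(v,z')\ge\mu M(S,z'),
\]
with equality at $z'=z$. Move $z'$ smoothly so that $w_{ij}$ changes at unit rate and the other two side lengths stay fixed. The left side has derivative $A_{ij}(E)$. By Lemma~\ref{lem:standard}, the right side has derivative $\mu A_{ij}(S)$, since $z'_{kl}\cdot z_{kl}/w_{kl}$ agrees with $|z'_{kl}|$ to first order. The two derivatives must be equal.

Next move $E$ by the flow of a field $X$. The difference of the two sides of \eqref{eq:mu} has a minimum at time zero. By (e) and Proposition~\ref{prop:I},
\[
\int\dv_\Sigma X\,d\sigma=\mu\sum_{i=1,2}p_i\int_{\partial^*E_i}X\cdot\nu
=\mu\sum_{i<j}p_{ij}\int_{\Sigma_{ij}}X\cdot\nu_{ij}.
\]
This is the claim about mean curvature. Hence $W$ is $\mu^3$ times the Willmore energy of $S$, which is $16\pi s$ by Lemma~\ref{lem:standard}.
\end{proof}

\section{Triple points}\label{sec:triple}

It remains to find a point where $\sigma$ has density at least $s$. Call $y$ a \emph{triple point} if every ball centered at $y$ meets all three regions in positive volume. The triple points form a closed set $T$. Our first lemma is the standard infiltration estimate for immiscible fluids \cite{W1}, \cite{Le}.

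\begin{lemma}\label{lem:infil}
There are $\delta,r_0>0$ such that $|E_k\cap B_r(y)|\ge\delta r^3$ for all $y\in T$, all $r\le r_0$ and all $k$.
\end{lemma}

\begin{proof}
Let $B=B_r(y)$ and $m(r)=|E_k\cap B|$, which is positive. Name the other two regions $E_i$ and $E_j$ so that $\Sigma_{ki}$ has at least as much area in $B$ as $\Sigma_{kj}$. Transfer $E_k\cap B$ to $E_i$. Inside $B$ this removes the perimeter of $E_k$, does not increase that of $E_i$, and does not change that of $E_j$. For almost every $r$, the new interface on $\partial B$ has area $m'(r)$.

The volumes change by at most $m$, and $I$ is Lipschitz near $v$. So for small $r$, inequality \eqref{eq:mu} shows that $F$ cannot drop by more than $Cm$. That is,
\[
c_kP(E_k;B)\le w_{ik}m'+Cm .
\]
The isoperimetric inequality for $E_k\cap B$ now gives
\[
\iota(m)\le P(E_k;B)+m'\le C'(m'+m).
\]
If $r_0$ is small then $C'm\le\iota(m)/2$. Thus $(m^{1/3})'$ is bounded below by a positive constant, and the lemma follows by integration.
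\end{proof}

\begin{lemma}\label{lem:uncountable}
The set $T$ is uncountable.
\end{lemma}

\begin{proof}
Suppose that $T$ is countable. We show that $\Sigma_{01}$ satisfies \eqref{eq:H} by itself, and that it has too little Willmore energy to do so.

Every point outside $T$ has a neighborhood that misses one region, and so meets at most one interface. By a partition of unity, the area measure of $\Sigma_{01}$ alone satisfies \eqref{eq:H}, with $H=\mu p_{01}/w_{01}$, for all fields supported away from $T$.

Given an arbitrary $X$, cover the countable compact set $T\cap\operatorname{spt}X$ by finitely many balls with radii $r_l$, where $\sum r_l<\varepsilon<1$. For each ball take a cutoff function that vanishes on it, equals one outside the concentric ball of radius $2r_l$, and has gradient at most $2/r_l$. Multiply $X$ by all these functions. By the area bound in Lemma~\ref{lem:LY}, each side of \eqref{eq:H} changes by at most $C\sum r_l<C\varepsilon$. So \eqref{eq:H} holds on $\Sigma_{01}$ for every $X$.

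Since $\Sigma_{01}$ has positive area, it has a point of density one, and Lemma~\ref{lem:LY} gives $\int_{\Sigma_{01}}H^2\,d\HH^2\ge16\pi$. But by Proposition~\ref{prop:variation} this integral is $\mu^3$ times the corresponding integral over an outer cap of $S$. That cap is a proper part of a sphere, so its integral is less than $16\pi$. Since $\mu\le1$, this is a contradiction.
\end{proof}

We now blow up at two nearby triple points at once, in the manner of the stratification arguments of Federer and Almgren; see \cite{W2}. The limit is a cone with two vertices, and hence a union of wedges.

\begin{proposition}\label{prop:triple}
There are uncountably many points $y$ with $\Theta(y)\ge s$.
\end{proposition}

\begin{proof}
The pairs $(y,f_y)$ with $y\in T$ form an uncountable subset of the separable metric space $\R^3\times L^2(\sigma)$. Only countably many of them can be isolated. So for uncountably many $y\in T$ there are points $y_n\ne y$ with $y_n\to y$ and $f_{y_n}\to f_y$ in $L^2(\sigma)$. Fix such a point $y$, and put $r_n=|y_n-y|$. For each $R$,
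\begin{equation}\label{eq:small}
\int_{B_{Rr_n}(y)}\bigl(f_y^2+f_{y_n}^2\bigr)\,d\sigma\to0 .
\end{equation}

Let $E^n=(E-y)/r_n$, with area measure $\sigma^n$, and let $q_n=(y_n-y)/r_n$. By Lemma~\ref{lem:LY}, $\sigma^n(B_R)\le CR^2$. Passing to a subsequence, $q_n$ tends to a unit vector $q$, and $E^n$ tends in $L^1_{\rm loc}$ to a partition $D$ with locally finite perimeter. The integral in \eqref{eq:small} is scale invariant, so the Cauchy--Schwarz inequality gives
\[
\int_{B_R}\bigl(|x\cdot\nu|+|(x-q_n)\cdot\nu|\bigr)\,d\sigma^n\to0 .
\]
Hence the characteristic function $\chi$ of each $D_i$ satisfies $x\cdot\nabla\chi=0$ and $q\cdot\nabla\chi=0$ as distributions. In other words, $D_i$ is invariant under dilations and under translations along $q$. Having locally finite perimeter, it is a finite union of wedges with edge $\R q$.

By Lemma~\ref{lem:infil}, all three sets $D_i$ have positive volume. So the boundary of each contains at least two half-planes, and $P(D_i;B_1)\ge\pi$. By lower semicontinuity,
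\[
\pi\Theta(y)=\lim_{n\to\infty}\sigma^n(B_1)\ge\sum_ic_iP(D_i;B_1)\ge\pi s .\qedhere
\]
\end{proof}

\section{Minimization}\label{sec:min}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take an extremal pair and a point $y$ given by Proposition~\ref{prop:triple}. Equations \eqref{eq:W} and \eqref{eq:LY} give
\begin{equation}\label{eq:final}
16\pi\mu^3s=16\pi\Theta(y)+\int(4f_y-H)^2\,d\sigma\ \ge\ 16\pi s .
\end{equation}
Therefore $\mu=1$, and standard bubbles minimize.

Now let $E$ be any minimizer for the triangle $z$ and the volumes $v$. Then $(E,z)$ is extremal, so equality holds in \eqref{eq:final} at every point given by Proposition~\ref{prop:triple}. Choose three such points $y_1,y_2,y_3$. At each of them $\Theta=s$, and for almost every $x$ in the interfaces,
\[
4(x-y_l)\cdot\nu(x)=H\,|x-y_l|^2,\qquad l=1,2,3.
\]
This equation says that $y_l$ lies on the sphere through $x$ with normal $\nu(x)$ and mean curvature $H$, or on the tangent plane at $x$ if $H=0$. Since $H\ne0$ on $\Sigma_{01}$, the three points lie on a sphere. So they are not collinear, and they determine a circle $\Gamma$.

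Only one plane, and at most two spheres of any given radius, contain $\Gamma$. As $H$ is constant on each interface, $\sigma$ is carried by finitely many spheres and planes through $\Gamma$. These divide space into finitely many pieces, arranged cyclically around $\Gamma$. The regions of $E$ have no perimeter inside a piece, so each region is a union of pieces. Its boundary therefore consists of $n_i\ge2$ whole caps bounded by $\Gamma$. But
\[
s=\Theta(y_1)=\tfrac12\sum_ic_in_i ,
\]
so every $n_i$ equals $2$. Thus each interface is a single cap. Integrating by parts in \eqref{eq:H} shows that \eqref{eq:balance} holds along $\Gamma$.

To identify $E$, place the origin at $y_1$. By \eqref{eq:balance} there is a triangle $z'$ with $z'_{ij}=-w_{ij}\nu_{ij}(0)$, and it is a rotation of $z$. The cap $\Sigma_{ij}$ has mean curvature $p_{ij}/w_{ij}$, so it satisfies \eqref{eq:normal} with $b=z'_{ij}$ and $t=p_{ij}$. The divergence theorem, applied as in Lemma~\ref{lem:standard}, gives
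\[
M(E,z')=F(E,z')=I(v,z').
\]
By Proposition~\ref{prop:I}, $E=S(p,z')$, which is a rotation of $S(p,z)$.
\end{proof}

The main result is the special case of equal weights and equal volumes.

\begin{restated}
Among all surfaces in $\R^3$ that enclose and separate two regions of the same given volume, the double bubble has least area, and no other surface does.
\end{restated}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Let $z$ be equilateral with side one, and let $S=S(p,z)$ have both volumes equal to $v$. The reflection exchanging $z_1$ and $z_2$, together with the uniqueness of $p$, shows that $p_1=p_2$. So the middle interface is a flat disk, and $S$ is the double bubble. Its outer caps lie on spheres of radius $\rho=2/p_1$ whose centers are at distance $\rho$. Hence $v=9\pi\rho^3/8$, and the total area is
\[
\tfrac{27}{4}\pi\rho^2=(243\pi v^2)^{1/3}.
\]

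By (a), any surface of finite area enclosing two regions of volume $v$ defines a cluster $E$ and contains its interfaces. Its area is therefore at least $F(E,z)$, which is at least $F(S,z)$ by Theorem~\ref{thm:general}. If equality holds, then $E$ is congruent to $S$, so the surface contains a double bubble. The rest of the surface is relatively open and has area zero, and so is empty.
\end{proof}

\end{document}
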